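\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fE}{\mathcal{E}}
\newcommand{\fA}{\mathcal{A}}
\newcommand{\fT}{\mathcal{T}}
\newcommand{\m}{\mathbf{m}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Extension estimates for all smooth surfaces]{Extension estimates for all smooth surfaces in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Fourier restriction conjecture, off the scaling line, for every compact smooth surface in $\R^3$ equipped with its affine surface measure. The Gaussian curvature may be negative, may change sign, and may vanish to any order.
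\end{abstract}
\maketitle

\section{Introduction}

This article concerns the Fourier extension problem in $\R^3$ when nothing is assumed about curvature. Let $\Sigma\subset\R^3$ be a compact $C^\infty$ surface, possibly with boundary, with surface measure $d\sigma$ and Gaussian curvature $\kappa_\Sigma$. Its affine surface measure is $d\mu:=|\kappa_\Sigma|^{1/4}d\sigma$. The affine form of Stein's conjecture predicts that $d\mu$ obeys the same estimates as the measure on the sphere. We confirm this in the interior of the range.

\begin{theorem}\label{main}
If $q>3$ and $p>(q/2)'$, then $\|\widehat{f\,d\mu}\|_{L^q(\R^3)}\leq C_{\Sigma,p,q}\|f\|_{L^p(\mu)}$.
\end{theorem}

In particular, we can say exactly which surfaces satisfy Stein's conjecture for bounded data and ordinary surface measure.

\begin{corollary}\label{cor}
The map $f\mapsto\widehat{f\,d\sigma}$ is bounded from $L^\infty(\Sigma)$ to $L^q(\R^3)$ for all $q>3$ if and only if $|\kappa_\Sigma|^{-\alpha}\in L^1(\sigma)$ for all $0<\alpha<1/2$.
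\end{corollary}

The condition holds whenever $\kappa_\Sigma$ vanishes only to first order. It therefore covers the standard torus and generic closed surfaces of every genus.

Both results come from a uniform estimate for polynomials. Let $U:=[-1,1]^2$. Given a phase $\phi$, write $H:=\det\nabla^2\phi$ and
\[
\fE f(t,x):=\int e^{2\pi i(x\cdot\xi-t\phi(\xi))}f(\xi)\,d\xi,\qquad
\|f\|_*^3:=\int|f|^3|H|^{-1/2},\qquad L^3_T:=L^3([0,T]\times\R^2).
\]

\begin{theorem}\label{poly}
If $\phi$ is a real polynomial of degree at most $d$ with coefficients in $[-1,1]$, then
$\|\fE f\|_{L^3_R}\leq C_{d,\varepsilon}R^\varepsilon\|f\|_*$
for all $\varepsilon>0$, $R\geq1$, and $f$ supported in $U$.
\end{theorem}

\begin{remark}
Unless $\kappa_\Sigma\equiv0$, the conditions $q>3$ and $p\geq(q/2)'$ are necessary in Theorem \ref{main}. We do not obtain the line $p=(q/2)'$. Apart from standard results, the proof uses one external theorem: the estimate for families of lines from the preprint \cite{OA1}, stated below as Theorem \ref{OA}.
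\end{remark}

For positively curved surfaces, the range $q>22/7$ of Wang and Wu \cite{WW} was recently extended to $q>3$ by OpenAI \cite{OA1,OA2}; see also \cite{OA3} for higher dimensions. For negatively curved surfaces, the range $q>13/4$ is due to Cho and Lee \cite{CL} for the hyperbolic paraboloid, to Bruce \cite{Br} for the one-sheeted hyperboloid, and to Buschenhenke, M\"uller, and Vargas \cite{BMV} and Guo and Oh \cite{GO} in general. Demeter and Wu \cite{DW} and then Guo, Liu, and Xi \cite{GLX} reached $q>22/7$, and Craig and Stovall \cite{CS} treated the corresponding scaling line. For surfaces whose curvature may vanish, the general results known to us are based on $L^2$, and so concern $q\geq4$; see \cite{Ob,CKZ,IM,Li}. The planar analogue of Theorem \ref{main} goes back to Sj\"olin \cite{Sj}.

We follow \cite{OA1} in propagating a nonconcentration condition along paths of wave packets, with second and fourth moment bounds controlling the oscillation. On a general surface the packets are eccentric, and their orientations rotate with the frequency. Many of them can then cross in a small set, and the condition fails to propagate. Our main observation is that, after a broad--narrow reduction performed on the image of the Gauss map, this happens only for packets whose velocities lie in one of a fixed family of thin strips. Those packets can be handled by induction on the area of the Gauss image.

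Section 2 states the resulting square function estimate, Theorem \ref{sq}, and proves two geometric lemmas. Section 3 derives the results above from Theorem \ref{sq}, and Section 4 proves that theorem.

\medskip{\bf Notation and terminology.} Implicit constants may depend on $d$ and on small parameters already fixed, but never on the coefficients of $\phi$ or on a large scale. Constants in exponents of the form $O(\eta)$ are absolute. The \emph{spectrum} of a function is the support of its Fourier transform, and $m(D)$ is a multiplier in $x$. Dilates of convex sets are taken about their centers, and ellipses are centered at the origin. We call $\nabla\phi(\xi)$ the \emph{velocity} of $\xi$.

\section{Flat caps and the geometry of the Gauss map}

Let $\phi$ be a real polynomial of degree at most $d$ with $H\not\equiv0$. By B\'ezout's theorem, each velocity has $O(1)$ preimages at which $H\neq0$. Hence, if $f$ is supported in $F$, H\"older's inequality and Plancherel's theorem give
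\begin{equation}\label{triv}
\|f\|_2^3\lesssim|\nabla\phi(F)|^{1/2}\|f\|_*^3,\qquad
\|\fE f\|_{L^3_T}^3\lesssim T|F|^{1/2}|\nabla\phi(F)|^{1/2}\|f\|_*^3.
\end{equation}
The ratio $\|\fE f\|_{L^3_T}/\|f\|_*$ is unchanged by affine changes of $\xi$, by adding an affine function to $\phi$, and by replacing $(\phi,T)$ with $(\phi/\lambda,\lambda T)$. Translations of $\fE f$ correspond to modulations of $f$, so the position of the time interval is irrelevant.

For a parallelogram $\theta=c_\theta+L_\theta U$, put $\theta^*:=\frac12L_\theta^{-\top}U$, $v_\theta:=\nabla\phi(c_\theta)$, and
\[
\|\phi\|_\theta:=\sup_{\xi\in\theta}|\phi(\xi)-\phi(c_\theta)-v_\theta\cdot(\xi-c_\theta)|.
\]
Suppose that $\|\phi\|_\theta\leq1/\sigma$. Since all norms on polynomials of degree at most $d$ are equivalent, $\nabla\phi(\theta)\subset v_\theta+C\sigma^{-1}\theta^*$. Moreover, if $f$ is supported in $\theta$ and $|t-t'|\lesssim\sigma$, integration by parts gives
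\begin{equation}\label{const}
\sup_{y\in C\theta^*}|\fE f(t',x+(t'-t)v_\theta+y)|^2\lesssim\int|\fE f(t,x+L_\theta^{-\top}z)|^2(1+|z|)^{-10}dz.
\end{equation}

\begin{theorem}\label{sq}
Let $1\leq\sigma_*\leq T$ and $0<\rho\leq1$. Let $\Theta$ be a family of $O(T)$ parallelograms $\theta$, with $\|\phi\|_\theta\leq1/\sigma_*$ and $|\xi|+|\nabla\phi(\xi)|\lesssim1$ on $\theta$. Let $F_\theta\subset\theta$ be disjoint sets. Suppose that $\Theta$ is divided into groups, indexed by integers $k$, and that there are vectors $n_k$ with $|n_k|\sim1$ such that
\begin{gather}
\sigma_*^{-1}\theta^*\subset C\{y:|y|\leq1,\ |n_k\cdot y|\leq\rho\},\label{H1}\\
|n_k-n_{k'}|\lesssim\rho|k-k'|\lesssim\rho+|n_k\cdot(\nabla\phi(\xi)-\nabla\phi(\xi'))|\label{H2}
\end{gather}
whenever $\theta,\theta'$ lie in groups $k,k'$ and $\xi\in F_\theta$, $\xi'\in F_{\theta'}$. Suppose also that $B\geq1$ and that $\|\fE g\|_{L^3_T}^3\leq B\|g\|_*^3$ whenever $g$ is supported in the union of the sets $F_\theta$ from a single group. Then, for every $\eta>0$,
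\[
\Big\|\Big(\sum_\theta|\fE(f\chi_{F_\theta})|^2\Big)^{1/2}\Big\|_{L^3_T}^3\lesssim_\eta T^\eta B\|f\|_*^3.
\]
\end{theorem}

We finish the section with two lemmas. The first inverts the Gauss map away from a curve. It requires no bound on the coefficients of $\phi$.

\begin{lemma}\label{sheet}
For $0<r<1$, there are $c=c(r,d)>0$ and an algebraic curve $Z$ of degree $O(1)$ with the following property. If $v_0\in U$ is at distance at least $r$ from $Z$, then $\nabla\phi:\C^2\to\C^2$ is a covering with $O(1)$ sheets over the complex ball $B(v_0,c)$. On each sheet, the moduli of $H$ and of each entry of $\nabla^2\phi$ vary by a factor $O_r(1)$.
\end{lemma}
\begin{proof}
Let $h$ be one of $\xi_1,\xi_2,H$, or a nonzero entry of $\nabla^2\phi$. Counting monomials, we find a relation $\sum_ja_j(\nabla\phi)h^j=0$ of degree $O(1)$. We may divide by a power of $h$ so that $a_0\neq0$. Let $\Delta$ be the product of all the nonzero coefficients $a_j$ of these relations, normalized so that $\sup_U|\Delta|=1$. For some $r'=r'(r,d)>0$, the set $\{|\Delta|<r'\}$ contains no disc of radius $r$ centered in $U$. Take $Z:=\{\Delta^2=r'^2\}$. Then $|\Delta(v_0)|\geq r'$, so each nonzero $a_j$ satisfies $|a_j|\sim_r\sup_U|a_j|$ on $B(v_0,c)$.

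The two largest terms of each relation have comparable size. Thus, above this ball, $|h|$ is always comparable to one of $O(1)$ positive constants. It follows that $\nabla\phi$ is a proper local biholomorphism there. The last assertion holds because each sheet is connected.
\end{proof}

A \emph{ruling} is a line on which $\phi$ is affine. With $e:=(\nabla\phi(\xi)-\nabla\phi(\zeta))^\perp$, define the polynomial
\[
\Gamma(\xi,\zeta):=\big(e\cdot\nabla^2\phi(\xi)e\big)\big(e\cdot\nabla^2\phi(\zeta)e\big).
\]
Its nonvanishing is the usual separation condition in the bilinear theory of hyperbolic surfaces; compare \cite{CS}.

\begin{lemma}\label{ruling}
Let $Q$ be a closed square near which $H\neq0$ and $\nabla\phi$ is injective. If $X\subset Q$ and $\Gamma=0$ on $X\times X$, then $X$ lies in a union of $O(1)$ points and $O(1)$ rulings.
\end{lemma}
\begin{proof}
Put $X':=\{\xi\in Q:\Gamma(\xi,\cdot)=0\text{ on }X\}$. Then $X\subset X''\subset X'$, so $\Gamma=0$ on $X''\times X''$. The set $X''$ is semialgebraic of bounded complexity. It therefore suffices to show that every analytic arc $\gamma\subset X''$ lies in a ruling.

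By analyticity and symmetry, both factors of $\Gamma$ vanish on $\gamma\times\gamma$. A nondegenerate binary form has at most two null directions, so fixing $\xi$ shows that $\nabla\phi(\gamma)$ lies in a line. If $e$ is normal to this line, then $e\cdot\nabla^2\phi\,e=0$ and $\gamma'\cdot\nabla^2\phi\,e=0$ along $\gamma$. Since $\nabla^2\phi\,e\neq0$, the arc is parallel to $e$, and $\phi$ is affine on it.
\end{proof}

\section{Reduction to Theorem \ref{sq}}

We need the trilinear estimate of \cite{BCT} with no dependence on second derivatives. The proof is a variant of Bejenaru's \cite{Be}. Three sets of velocities are \emph{$\nu$-transverse} if every triangle with one vertex in each has area at least $\nu$.

\begin{lemma}\label{tri}
Let $N\geq2$ and $0<\nu\leq1/2$. If $f_1,f_2,f_3$ are supported in $B(0,N)$ and their velocities lie in $\nu$-transverse squares in a fixed bounded set, then for every $\eta>0$,
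\[
\int_0^N\!\!\int_{\R^2}\prod_j|\fE f_j|\lesssim_\eta\nu^{-C_\eta}N^\eta\prod_j\|f_j\|_2.
\]
\end{lemma}
\begin{proof}
Let $J:=(C/\nu)^{2/\eta}$, and cut the squares into squares of side at most $1/J$. By the quasiconvex decomposition of semialgebraic families \cite{KP}, the preimage of each is a union of $O(1)$ sets in which any two points are joined by a path of comparable length. So, at a cost $J^{O(1)}$, we may assume that the spectrum $\Sigma_j$ of $\fE f_j$ has diameter $O(N)$ and satisfies
\[
|\mathbf n_j\cdot(\zeta-\zeta')|\lesssim|\zeta-\zeta'|/J\qquad(\zeta,\zeta'\in\Sigma_j),
\]
where $\mathbf n_j=(1,v_j)$ and $|\det(\mathbf n_1,\mathbf n_2,\mathbf n_3)|\geq\nu$.

Let $c(s)$ be the best constant in $\|F_1F_2F_3\|_1\leq c(s)s^{-3/2}\prod\|F_j\|_2$ for $F_j$ with spectrum within $1/s$ of $\Sigma_j$. Bernstein's inequality gives $c(s)\lesssim1$ for $s\leq1/N$. Now let $F_j$ have spectrum within $1/(Js)$ of $\Sigma_j$. Fix a nonzero Schwartz function $\psi$ with spectrum in $B(0,1/2)$, and let $\pi_j(\omega)$ be a point of $\Sigma_j$ nearest to $\omega$. Then
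\[
\Psi_j(z):=\big\|\psi\big(\tfrac{\cdot-z}{s}\big)F_j\big\|_2=\Big\|\int s^3\hat\psi(s(\omega-\zeta))e^{2\pi iz\cdot(\zeta-\pi_j(\omega))}\hat F_j(\zeta)\,d\zeta\Big\|_{L^2(d\omega)}.
\]
Differentiating the integrand along $\mathbf n_j$ produces a factor $O(1/(Js))$. By Plancherel's theorem,
$\|\Psi_j\|_2+Js\|\partial_{\mathbf n_j}\Psi_j\|_2\lesssim s^{3/2}\|F_j\|_2$.
The supremum of $\Psi_j^2$ on a line parallel to $\mathbf n_j$ is controlled by the integral of $|\Psi_j\partial_{\mathbf n_j}\Psi_j|$ on that line. Hence the Loomis--Whitney inequality gives
\[
\|F_1F_2F_3\|_1\lesssim c(s)s^{-9/2}\int\Psi_1\Psi_2\Psi_3\lesssim\nu^{-1/2}c(s)(Js)^{-3/2}\prod\|F_j\|_2.
\]
Thus $c(Js)\leq C\nu^{-1/2}c(s)$, and $c(N)\lesssim\nu^{-1}N^\eta$. Apply this to $\fE f_j$ multiplied by a band-limited cutoff in $t/N$.
\end{proof}

We will use the following elementary dichotomy. A bounded collection of $r$-squares either contains three that are $r^2$-transverse or lies in a strip of width $O(r)$.

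\begin{proof}[Proof of Theorem \ref{poly}, assuming Theorem \ref{sq}]
Fix $0<\varepsilon<1/2$, and let $R$ be large. By \eqref{triv}, we may consider only functions supported in $\{\xi\in U:|H|\geq R^{-2}\}$. For a convex set $P$, let $B(P)$ be the best constant in $\|\fE f\|^3_{L^3_R}\leq B(P)\|f\|_*^3$ for such functions with velocities in $P$. We may confine $P$ to a fixed ball. Since $B(P)\lesssim R|P|^{1/2}$, the number $\mathcal S:=\sup_P|P|^{-\varepsilon}B(P)$ is finite. We will prove that
\begin{equation}\label{rec}
B(P)\leq CR^\varepsilon+\tfrac12\fA,\qquad\fA:=|P|^\varepsilon\mathcal S,
\end{equation}
whenever $|P|\geq R^{-2}$. This gives $\mathcal S\lesssim R^{3\varepsilon}$, and hence the theorem.

Change variables so that $P\subset U$ and $|P|\sim1$. The distortion is at most $R^{O(1)}$. Write $T$ for the length of the time interval in the current coordinates, put $u:=\fE f$, and normalize $\|f\|_*=1$. By the definition of $\mathcal S$,
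\begin{equation}\label{ind}
\|\fE g\|_{L^3_T}^3\lesssim\varrho^\varepsilon\fA\|g\|_*^3
\end{equation}
if $g$ vanishes where $f$ does and has velocities in a strip of width $O(\varrho)$. Let $r$ be a small constant, and let $Z$ be the curve in Lemma \ref{sheet}.

\emph{Step 1: velocities near $Z$.} This step resembles the argument of Lee and Vargas for the cone \cite{LV}. Suppose that the velocities of $f$ lie within $r$ of $Z$, and split $u=\sum u_\alpha$ according to a grid of $r$-squares of velocities. Cut the part of $Z$ near $U$ into $O(1)$ points and simple arcs. Cut each arc into consecutive subarcs whose convex hulls, except the last, have width exactly $C_0r$. Assign each $\alpha$ to a nearby point or subarc $\omega$, and let $u_\omega$ be the corresponding sum.

If $C_0$ is large, a bounded enlargement of the strip in the dichotomy contains no complete subarc. Its boundary may be assumed to meet $Z$ in $O(1)$ points, so it meets $O(1)$ of the $\omega$. Apply the dichotomy at each point to the squares with $|u_\alpha|\geq r^3|u|$. This gives
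\[
|u|\leq C\max_\omega|u_\omega|+C_r\max_{\rm transverse}|u_{\alpha_1}u_{\alpha_2}u_{\alpha_3}|^{1/3},
\]
with $C$ independent of $r$. By \eqref{ind}, \eqref{triv}, and Lemma \ref{tri}, we obtain $\|u\|_{L^3_T}^3\leq Cr^\varepsilon\fA+C_rR^\varepsilon$. Fix $r$ so that $Cr^\varepsilon\leq1/100$.

\emph{Step 2: normalization of a sheet.} From now on constants may depend on $r$. The rest of $f$ is a sum of $O(1)$ functions, each supported on one sheet $\xi=\xi(v)$ over a small disc of velocities. It suffices to show that, for every fixed $c_0>0$, each of them satisfies
\begin{equation}\label{goal}
\|u\|_{L^3_T}^3\leq C_{c_0}R^\varepsilon+c_0\fA
\end{equation}
when $R$ is large. We have $\nabla\xi=(\nabla^2\phi)^{-1}$. Dilate $\xi$ and $\phi$ by a common factor, rotate, and translate. By Lemma \ref{sheet}, we may then assume that the disc is centered at $0$, that $\xi(0)=0$, and that
\[
\|\nabla\xi\|\sim|\partial_1\xi_1|\sim1,\qquad|\det\nabla\xi|\sim\kappa\lesssim1
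\]
on a complex ball larger than the disc by a large constant factor. Since we began with $|H|\geq R^{-2}$, both $T$ and $1/\kappa$ are at most $R^{O(1)}$. Choose $\gamma$ small in terms of $\varepsilon$, then $\gamma'\ll\gamma\varepsilon$, and then $\eta\ll\gamma'\varepsilon$.

\emph{Step 3: the case $\kappa\leq R^{-\gamma'}$.} Use $s=\xi_1$ and $v_2$ as coordinates on the sheet. In these coordinates $|\partial_{v_2}\xi_2|\sim\kappa$. From $d\phi=v_1\,ds+v_2\,d\xi_2$ and the Cauchy estimates, we find analytic functions $a,b$ with bounded derivatives such that
\[
\xi_2=b(s)+O(\kappa),\quad\phi=a(s)+O(\kappa),\quad v_1=a'(s)-v_2b'(s)+O(\kappa),\quad|a''|\sim1.
\]
Let $\rho:=\kappa^{1/2}$, let $f_k$ be the part of $f$ where $s\in[k\rho,(k+1)\rho)$, and let $n_k:=(1,b'(k\rho))$. The formula for $v_1$ gives \eqref{H2}, because the disc is small. It also shows that the velocities of $f_k$ lie in a strip of width $O(\rho)$ normal to $n_k$.

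The support of $f_k$ is covered by $O(1)$ parallelograms that lie in the sheet and have sides $c\rho n_k$ and $c\kappa(0,1)$. These form group $k$. They satisfy $\|\phi\|_\theta\lesssim\kappa$, and \eqref{H1} holds with $\sigma_*\sim1/\kappa$. If $T<\sigma_*$, increase $T$ to $\sigma_*$. The last hypothesis of Theorem \ref{sq} then holds with $B\sim1+\rho^\varepsilon\fA$. This follows from \eqref{triv} if $T$ was increased and from \eqref{ind} otherwise.

After a cutoff in time, the spectrum of $u$ in the variables $(t,x_1)$ lies within $O(\kappa)$ of an arc of curvature $\sim1$. The planar reverse square function estimate, which holds in $L^p$ for $2\leq p\leq4$ with logarithmic loss \cite{Co}, and Theorem \ref{sq} yield
\[
\|u\|_{L^3_T}^3\lesssim R^\eta(1+\rho^\varepsilon\fA).
\]
This proves \eqref{goal}.

\emph{Step 4: the case $\kappa>R^{-\gamma'}$.} Here we use the method of Bourgain and Guth \cite{BG}. Let $\rho\sim R^{-\gamma}$ be dyadic. By \eqref{triv}, we may assume that $T\geq\rho^{-3}$. Split $u=\sum u_\alpha$ according to $\rho$-squares of velocities, and put
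\[
c_\alpha:=|u_\alpha|*\rho^3(1+\rho|\cdot|)^{-10},\qquad\mathbf s:=\Big(\sum c_\alpha^2\Big)^{1/2}.
\]
The spectrum of $u_\alpha$ has diameter $O(\rho)$. Hence $|u_\alpha(z+y)|\lesssim(1+\rho|y|)^{10}c_\alpha(z)$, and $c_\alpha$ is essentially constant on each cube $Q$ of side $1/\rho$. Call $\alpha$ significant for $Q$ if $c_\alpha\geq\rho^3\max_{\alpha'}c_{\alpha'}$ at the center of $Q$. Any sum of insignificant terms is $O(\mathbf s)$ on $Q$.

Cubes with three transverse significant squares contribute $O(R^\varepsilon)$, by Lemma \ref{tri} applied to translates and by the choice of $\gamma$. For any other cube, the significant squares lie within $O(\rho)$ of a line $\ell=\{v_0+se\}$, with $|e|=1$. Let $g(s):=e\cdot\nabla\xi(v_0+se)e$ on the chord of $\ell$ in a fixed enlargement of the disc. Let $r_1$ be a small dyadic constant.

Suppose first that $|g|\leq r_1^2$ on the chord. We can factor
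\[
e\cdot\nabla\xi\,e=\partial_1\xi_1\,(e_1-m_+e_2)(e_1-m_-e_2).
\]
The functions $m_\pm$ are bounded and holomorphic, since $\det\nabla\xi$ has no zeros on the complex ball. They are therefore Lipschitz. So the lines of this kind passing within $O(r_1)$ of a given point have directions within $O(r_1)$ of two values. A maximal $r_1$-separated family of these lines gives strips $S$ of width $O(r_1)$ with bounded overlap, and $|u|\lesssim\max_S|u_S|+\mathbf s$ on $Q$.

Otherwise, for some $c(r_1)>0$, the set $\{|g|\leq c(r_1)\}$ consists of $O(1)$ intervals of length at most $r_1$. The number is bounded because $g$ is semialgebraic, and the lengths are small by a normal families argument. Group the $\alpha$ into $r_1$-squares $\beta$, and let $u_{\ell,\beta}$ be the sum over those $\alpha\subset\beta$ within $O(\rho)$ of $\ell$. Then $u_{\ell,\beta}=u_\beta+O(\mathbf s)$, and so on $Q$,
\[
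|u|\lesssim\max_\beta|u_\beta|+\mathbf s+C_{r_1}\max_{\beta,\beta'}|u_{\ell,\beta}u_{\ell,\beta'}|^{1/2}.
\]
In the last term, $\beta$ and $\beta'$ are at distance at least $10r_1$ from each other and from the exceptional intervals. Along $\ell$, the planar curve $(e\cdot\xi,\phi-v_0\cdot\xi)$ has derivative $g(s)(1,s)$. Thus the sum map for its arcs over $\beta$ and $\beta'$ is bi-Lipschitz. The $O(\rho)$-neighborhoods of the spectra of the relevant products $u_\alpha u_{\alpha'}$ consequently have overlap $O_{r_1}(1)$, and
$\int_Q|u_{\ell,\beta}u_{\ell,\beta'}|^2\lesssim_{r_1}\int_Q\mathbf s^4$.

Using H\"older's inequality, summing over $Q$, and applying \eqref{ind}, we get
\[
\|u\|_{L^3_T}^3\lesssim R^\varepsilon+r_1^\varepsilon\fA+C_{r_1}\int_{|t|\leq2T}\mathbf s^3.
\]
By Jensen's inequality, the last integral is controlled by an average of the same integrals for $(\sum|u_\alpha(\cdot+y_\alpha)|^2)^{1/2}$. Cover the frequency support of each $u_\alpha$ by $O(\kappa^{-2})$ squares of side $\kappa\rho$. Since $\|\nabla^2\phi\|\lesssim1/\kappa$ on the sheet, Theorem \ref{sq} applies to these squares. We take $\sigma_*\sim1/(\kappa\rho^2)$, $n_k=(1,0)$, and one group for each column of squares $\alpha$. The integral is therefore $O(\kappa^{-C}R^\eta(1+\rho^\varepsilon\fA))$. Taking $r_1$ small proves \eqref{goal}, and hence \eqref{rec}.
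\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\Sigma$ is the graph over $U$ of a smooth function $\phi$, so that $d\mu=|H|^{1/4}d\xi$. Cut $U$ into squares of side about $R^{-\varepsilon}$. On each, $\phi$ differs by $O(R^{-5})$ in $C^2$ from a Taylor polynomial of degree $O(1/\varepsilon)$. The set $\{|H|\leq R^{-2}\}$ is handled as in \eqref{triv}, and elsewhere the two Hessian determinants are comparable. Expand the exponential of the error in a power series. Theorem \ref{poly} then gives
\begin{equation}\label{loc}
\|\widehat{f\,d\mu}\|_{L^3(B_R)}\lesssim R^{C\varepsilon}\|f\|_{L^3(\mu)}.
\end{equation}

Next, $|\hat\mu(z)|\lesssim|z|^{-1/10}$. To see this, freeze $|H|^{1/4}$ and replace $\phi$ by its quadratic Taylor polynomial on squares of side $|z|^{-2/5}$. The error is $O(|z|^{-1/10})$. Since $\|\nabla^2\phi\|\geq|H|^{1/2}$, van der Corput's lemma bounds the main term by the same amount.

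We now follow Tao \cite{Tao}. Let $g_1,\dots,g_N$ be supported in balls of radius $R$ whose centers $z_k$ are $(RN)^{C'}$-separated, with $\sum\|g_k\|_{3/2}^{3/2}=1$. Take a smooth partition of unity $\{\chi_Q\}$ at scale $(RN)^{-C}$. On the support of $\chi_Q$, the function $\hat g_k$ equals $c_{k,Q}e^{-2\pi iz_k\cdot\zeta}$ up to a large negative power of $RN$. If $C'\gg C$, the decay of $\hat\mu$ makes these exponentials orthogonal in $L^2(\chi_Q\mu)$ up to an error that is summable in $Q$. By H\"older's inequality,
\[
\int\Big|\sum\hat g_k\Big|^{3/2}d\mu\lesssim1+\sum_Q\Big(\sum_k|c_{k,Q}|^2\Big)^{3/4}\int\chi_Q\,d\mu\lesssim1+\sum_k\int|\hat g_k|^{3/2}d\mu.
\]
By duality, \eqref{loc} holds on the union of the balls. Tao's covering lemma says that, for any $n$, a union of $N$ unit cubes is covered by $O(nN^{1/n})$ such separated families, with radii $N^{O_n(1)}$. Hence the norm on any union of $N$ unit cubes is $O_\varepsilon(N^\varepsilon)$ for every $\varepsilon$. Since $\widehat{f\,d\mu}$ is locally constant at unit scale, applying this to its level sets gives $L^3(\mu)\to L^q$ for every $q>3$. Interpolation with $L^1\to L^\infty$ and H\"older's inequality finish the proof.
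\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $(q/2)'<p<3$, Theorem \ref{main} gives
$\|\widehat{f\,d\sigma}\|_q^p\lesssim\int|f|^p|\kappa_\Sigma|^{-(p-1)/4}d\sigma$.
This proves sufficiency.

For necessity, work in a graph patch, let $\kappa$ be small, and put $\delta:=\kappa^4$. On a $\delta^{1/3}$-square meeting $\{|H|\leq\kappa\}$, the phase is quadratic up to $O(\delta)$. Diagonalizing, we can tile the square by rectangles $\theta$ of area $\sim\delta\kappa^{-1/2}$ with $\|\phi\|_\theta\lesssim\delta$. The squares meeting the boundary have total area $O(\delta^{1/3})$ and may be ignored. Each rectangle satisfies $\|\fE\chi_\theta\|_q^q\gtrsim\delta^{-1}|\theta|^{q-1}$. Translate these extensions far apart and add them. The $L^\infty\to L^q$ bound then forces
\[
|\{|H|\leq\kappa\}|\lesssim\kappa^{\frac12-\frac72(q-3)}.
\]
Now let $q\downarrow3$.
\end{proof}

\section{Proof of Theorem \ref{sq}}

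\subsection{Preliminaries}
Fix a small $\eta>0$. For an ellipse $E$ with semiaxes $a\geq b$, write $\langle E\rangle:=a^{1+\eta}b^{1-\eta}$. The following is the geometric propagation theorem of \cite[Section 2]{OA1}.

\begin{theorem}[OpenAI]\label{OA}
There is $\varsigma=\varsigma(\eta)>0$ such that the following holds for all $D\geq1$, $\iota>0$, and $s\in[\eta,1]$, when $M$ is a power of $2$ that is large in terms of $\eta,D,\iota$. Let $(\ell,t)$ be a random pair, where $t\in[0,1)$ and the label $\ell$ determines $(v,x)$ in a fixed bounded subset of $\R^2\times\R^2$. Assume:
\begin{itemize}
\item[(i)] Given $\ell$, for each dyadic $r\in[1/M,1]$, the law of $t$ charges at most $M^\varsigma r^{-s}$ dyadic intervals of length $r$, each with probability at most $M^\varsigma r^s$.
\item[(ii)] $\PP(v\in v_0+E,\ x\in x_0+E)\leq\Lambda\langle E\rangle$ for all $v_0,x_0$ and all $E$ with semiaxes in $[M^{-D},1]$.
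\end{itemize}
Then there is a measure $\nu\leq\PP$, of mass at least $M^{-\iota}$, such that
\[
\nu(t\in J,\ v\in v_0+E,\ x+t_Jv\in x_0+M^{-1}E)\leq M^{-1-2s+12\eta}\Lambda\langle E\rangle
\]
for all dyadic $J=[t_J,t_J+1/M)$, all $v_0,x_0$, and all $E$ with semiaxes in $[M^{1-D},1]$.
\end{theorem}

In \cite{OA1} this is stated along sequences and for fixed $s$, and the passage to a uniform statement is explained there. Uniformity in $s$ follows from the compactness of $[\eta,1]$.

The analytic input is a decoupling inequality that controls second and fourth moments at once. For $\tau>0$, set
\[
\|F\|_\tau:=\inf_{F=a+b}\big(\|a\|_{L^4(\R^3)}+\tau\|b\|_{L^\infty_tL^2_x}\big).
\]
This is a lattice norm, and Minkowski's inequality gives $\|(\sum|F_j|^2)^{1/2}\|_\tau^2\leq2\sum\|F_j\|_\tau^2$.

\begin{proposition}\label{dec}
There is $C_1=C_1(d,\eta)\geq1$ with the following property. Suppose that $\phi(0)=0$, $\nabla\phi(0)=0$, $\|\phi\|_U\leq1$, and $K\geq2$. Then there are at most $K^{C_1}$ rectangles $S\subset C_1U$, with sides at least $1/(C_1K)$, and functions $m_S\in C_c^\infty(\frac12S)$ such that
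\[
\|\phi\|_S\leq1/K,\qquad\sum|m_S|^2\leq C_1K^\eta,\qquad|\partial^\beta m_S|\lesssim_\beta K^{C_1(1+|\beta|)},
\]
and
\begin{equation}\label{decin}
\|F\|_\tau^2\leq\sum_S\|m_S(D)F\|_\tau^2\qquad\text{for all }\tau>0
\end{equation}
whenever the spectrum of $F$ lies over $U$ and within vertical distance $1/(C_1K)$ of the graph of $-\phi$.
\end{proposition}

The corresponding $L^4$ inequality is due to Guth, Maldague, and Oh \cite{GMO}, following Li and Yang \cite{LY}. Because the rectangles overlap, we cannot simply interpolate their result, so we give a proof. The next lemma adapts the argument of Demeter and Wu \cite{DW}; see also \cite{GLX}.

\begin{lemma}\label{bil}
Fix $\phi$ and compact sets $\alpha_1,\alpha_2$ such that $H\neq0$ on both and $\Gamma\neq0$ on $\alpha_1\times\alpha_2$. For small $\delta$, let $F_j=\sum_qF_q$, where $q$ runs over the $\delta^{1/2}$-squares near $\alpha_j$, and $F_q$ has spectrum within $O(\delta)$ of the graph over $Cq$. Then, for every $\epsilon>0$,
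\[
\|F_1F_2\|_2^2\lesssim_{\phi,\alpha_1,\alpha_2,\epsilon}\delta^{-\epsilon}\prod_j\sum_q\|F_q\|_4^2.
\]
\end{lemma}
\begin{proof}
Let $k:=\delta^{-\epsilon^2}$ and $l:=\delta^{-\epsilon}$. For a set $\omega$, let $F_\omega$ be the sum of the $F_q$ with centers in $\omega$. Call $(\omega_1,\omega_2)$ admissible of size $a$ if both sets have diameter at most $a$ and, for $c_j\in\omega_j$,
\[
|\nabla\phi(c_1)-\nabla\phi(c_2)|\gtrsim la,\qquad|e\cdot\nabla^2\phi(c_j)e|\gtrsim1,
\]
where $e$ is a unit normal to $\nabla\phi(c_1)-\nabla\phi(c_2)$. Let $\mathcal D(a)$ be the best constant in the desired inequality for such pairs. We will iterate only $O(\epsilon^{-2})$ times, so the admissibility constants may change at each step.

Suppose that $lk\delta^{1/2}\leq a\leq1/l$. Tile each $\omega_j$ by rectangles $s$ of length $a/k$ along $e$ and width $a/l$. A term $\int F_{s_1}\overline{F_{s_1'}}\,\overline{F_{s_2}}F_{s_2'}$ in $\|F_{\omega_1}F_{\omega_2}\|_2^2$ vanishes unless the corresponding frequencies satisfy
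\begin{equation}\label{quad}
\xi_1-\xi_1'=\xi_2-\xi_2'=:h,\qquad\phi(\xi_1)-\phi(\xi_1')=\phi(\xi_2)-\phi(\xi_2')+O(\delta).
\end{equation}
By Taylor's theorem, $h$ lies within $O(a/l)$ of $\R e$. The terms with $|h|\leq10a/k$ contribute $O(\sum\|F_{s_1}F_{s_2}\|_2^2)$. The others contribute at most $\prod_j\sum\|F_{s_j}F_{s_j'}\|_2$, where the sums run over rectangles in nearby rows at distance at least $a/k$.

Consider \eqref{quad} again for such a pair $s,s'$. The second difference of $\phi$ is an average of $h\cdot\nabla^2\phi\,(\xi_1-\xi_2)$. Since $e$ is not a null direction, this forces $|h|\lesssim a/l$. Therefore
\[
\|F_sF_{s'}\|_2^2\lesssim k^C\sum\|F_zF_{z'}\|_2^2,
\]
where $z,z'$ run over squares of diameter $a/(lk)$. The pairs $(z,z')$ are admissible. Indeed, their new direction is nearly parallel to $e':=(\nabla^2\phi\,e)^\perp$, and $e'\cdot\nabla^2\phi\,e'=H\,e\cdot\nabla^2\phi\,e$. Each rectangle belongs to $O(k)$ distant pairs, so
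\[
\mathcal D(a)\lesssim\mathcal D(2a/k)+k^C\mathcal D(a/(lk)).
\]
The second alternative occurs at most $1/\epsilon$ times along any branch of the iteration. The initial reduction to $a=1/l$ and the final scales $a<lk\delta^{1/2}$ cost $l^C$, by the triangle inequality. The total loss is $\delta^{-C\epsilon}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dec}]
Fix $\phi$, now allowing $H\equiv0$. Call a compact set $X\subset\R^2$ \emph{good} if, for every $\gamma>0$, there are finitely many parallelograms $S$, functions $m_S\in C_c^\infty(S)$, and numbers $\delta_S$ such that
\[
\|\phi\|_S<\delta_S\leq1/2,\qquad\sum\delta_S^\eta|m_S|^2\leq\gamma,
\]
and \eqref{decin} holds for all $F$ with spectrum in some neighborhood of the graph over $X$. A partition of unity with two members shows that $X$ is good if some $X_0\subset X$ and all compact subsets of $X\setminus X_0$ are good. In particular, finite unions of good sets are good. We claim that $U$ is good.

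Points and segments of rulings are good: use one small square or one thin rectangle. The following sets are also good:
\begin{itemize}
\item a compact arc with nonvanishing curvature;
\item a segment along which the second derivative of $\phi$ does not vanish;
\item a square on which $g''(e\cdot\xi)\neq0$, if $\phi(\xi)=g(e\cdot\xi)$ up to an affine function.
\end{itemize}
In each case the graph projects linearly onto a curved planar arc. Cut its $\delta$-neighborhood into pieces corresponding to arcs of length $\delta^{1/2}$. They lie over parallelograms with $\|\phi\|_S\lesssim\delta$. Their pairwise sums have bounded overlap, which gives $\ell^2$ decoupling in $L^4$ with a constant independent of $\delta$. Plancherel's theorem gives the same in $L^\infty_tL^2_x$. Given splittings $F_S=a_S+b_S$ of the pieces, apply to both terms a smooth Fourier cutoff adapted to a box containing the spectrum of $F_S$. These cutoffs are uniformly bounded on both spaces, so the decoupling holds in $\|\cdot\|_\tau$. Now let $\delta\to0$.

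After removing finitely many points, an algebraic curve consists locally of arcs and segments of the kinds above. Thus compact parts of algebraic curves are good. If $H\equiv0$, the polynomial $\phi$ has the form in the third case, and the claim follows. Otherwise it remains to treat a square $Q$ as in Lemma \ref{ruling}.

For small $r$, let $\mathcal F$ consist of enlarged $r$-squares covering $Q$ and of the $O(r)$-neighborhoods of a maximal $r$-separated family of rulings meeting $Q$. The null directions of $\nabla^2\phi$ are Lipschitz near $Q$, so $\mathcal F$ has bounded overlap there. Write $F=\sum F_\alpha$ using a partition of unity at a much smaller scale, with $N$ members. At a given point, consider the $\alpha$ for which $|F_\alpha|\geq|F|/(2N)$. If no two of these satisfy the hypothesis of Lemma \ref{bil}, then Lemma \ref{ruling} and compactness show that their centers lie in $O(1)$ members of $\mathcal F$. By inclusion--exclusion,
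\[
|F|\leq C\Big(\sum_V|F_V|^2\Big)^{1/2}+C_r\sum_{\alpha,\alpha'}\min(|F_\alpha|,|F_{\alpha'}|).
\]
Here $V$ runs over the intersections of members of $\mathcal F$, the function $F_V$ is the sum over centers in $V$, and the pairs $\alpha,\alpha'$ are as in Lemma \ref{bil}.

The multipliers defining the $F_V$ have bounded overlap and are supported in parallelograms with $\|\phi\|_S\lesssim r$. They contribute $O(r^\eta)$ to $\sum\delta_S^\eta|m_S|^2$. For the other terms, split the $\delta^{1/2}$-pieces as before, and use Lemma \ref{bil} with
\[
\min(|a_1+b_1|,|a_2+b_2|)\leq|a_1a_2|^{1/2}+|b_1|+|b_2|.
\]
They contribute $O_r(\delta^{\eta/2})$. Choosing $r$ and then $\delta$ small proves the claim.

The system obtained for $U$ with $\gamma=1$ also works for all polynomials near $\phi$. By compactness, finitely many systems serve all normalized polynomials. Starting with $(U,1)$, we iterate over pairs $(S,\Delta)$ with $\|\phi\|_S\leq\Delta$. We rescale $S$ to $U$, subtract the affine part of $\phi$, divide by $\Delta$, and apply one of the systems, multiplying $\Delta$ by the new $\delta_S$. Rescaling merely changes $\tau$ and multiplies both sides of \eqref{decin} by a constant. We stop when $\Delta\leq c/K$, for a small $c=c(d)$. Every step is permitted if $C_1$ is large.

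There are $O(\log K)$ generations. The final multipliers satisfy $\sum\Delta^\eta|m|^2\leq1$, with $\Delta\sim1/K$. This gives the bounds on their number, size, and derivatives. Multiply them by a cutoff that equals $1$ on $U$ and is supported in $2U$. Finally, replace each $S$ by a sufficiently large rectangle comparable to the $c/K$-neighborhood of $S\cap2U$. Equivalence of norms on polynomials gives $\|\phi\|_S\leq1/K$.
\end{proof}

\subsection{Main proof}
Normalize $\|f\|_*=1$. It suffices to prove Theorem \ref{sq} with a loss $T^{O(\eta)}$, and to do so along a subsequence of any sequence of instances with $T\to\infty$. We call a probability \emph{large} if it is at least $T^{-o(1)}$. Choose integers
\[
n\geq10/\varsigma,\qquad N_0\text{ with }n^{N_0}\geq20C_1/\eta,\qquad N_1\geq(10/(\varsigma\eta))^2,\qquad L:=n^{2N_0+N_1}.
\]
Implicit constants may depend on $L$.

Cut each $\theta$ into similar pieces with ratio about $T^{-\eta}$, and double these pieces. This costs $T^{O(\eta)}$ and lets us multiply $\sigma_*$ by about $T^{2\eta}$. Increase $T$ by about the same factor, so that $T=K^L$ with $K$ a power of $2$, and round $\sigma_*$ down to a power $K^{i_*}$. We now have $F_\theta\subset\frac12\theta$, and \eqref{H1} improves to
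\begin{equation}\label{H1'}
\sigma_*^{-1}\theta^*\subset T^{-\eta/2}\{y:|y|\leq1,\ |n_k\cdot y|\leq\rho\}.
\end{equation}
Put $\sigma_i:=K^i$ and $A:=K^{11C_1}$.

\emph{Caps.} The caps of level $i_*$ are the given $\theta$, with $f_\theta:=f\chi_{F_\theta}$. Given a cap of level $i\geq i_*$, rescale it to $U$, subtract the affine part of the phase, multiply the phase by $\sigma_i$, and apply Proposition \ref{dec}. The \emph{children} of the cap are the resulting rectangles $S$, each repeated once for every multi-index $\beta$ up to a large constant order. The function attached to a child is $K^{-10C_1|\beta|}(\partial^\beta m_S)f_\theta$, in the rescaled variables. Children inherit the group of their parent. In this way,
\begin{equation}\label{bes}
\|\phi\|_\theta\leq1/\sigma_i\quad\text{at level }i,\qquad\sum_{\theta\text{ of level }i}|f_\theta|^2\lesssim T^\eta|f|^2.
\end{equation}
If $\theta'$ is a child of $\theta$, then $\theta^*\subset C\theta'^*$ and $\theta'^*\subset CK\theta^*$. Write $u_\theta:=\fE f_\theta$.

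\emph{Packets.} A packet $p$ of level $i\geq i_*$ consists of a cap $\theta$ of that level, a dyadic interval $I=[t_p,t_p+\sigma_i)\subset[0,T)$, and a cell $q_p=x_p+\theta^*$ in the lattice tiling by $\theta^*$. We view it as the box swept out by $q_p$ moving with velocity $v_\theta$ during $I$. Its \emph{mass} and \emph{shape} are
\[
\m(p):=\sigma_i|q_p|\sup_{q_p}|u_\theta(t_p,\cdot)|^2,\qquad G_p:=\sigma_i^{-1}(q_p-x_p).
\]
For $0\leq i<i_*$, we obtain the packets of level $i$ by cutting each packet of level $i+1$ into $K^3$ similar boxes of equal mass, with the same cap. By \eqref{const}, the packets of one level with cap $\theta$ have total mass $O(T\|f_\theta\|_2^2)$.

Let $Y$ be a finite set of unit cubes, and let $Y_0$ be the set of level $0$ packets meeting them. We will prove that
\begin{equation}\label{target}
\m(Y_0)^3\leq T^{O(\eta)}B^2\,\#Y.
\end{equation}
This implies the theorem. Indeed, the total mass is $O(T)$, so \eqref{target} shows that the $3/2$ powers of the masses of the unit cubes sum to at most $T^{O(\eta)}B$. By \eqref{const}, the supremum of $\sum|u_\theta|^2$ on a unit cube is controlled by an average of its masses for translates of the $u_\theta$. These translates come from modulations of the $f_\theta$, so Minkowski's inequality applies. In proving \eqref{target}, we may assume that $\m(Y_0)\geq1$ and $\#Y\leq T^4$.

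The next lemma localizes decoupling to packets, in the spirit of \cite{GIOW}.

\begin{lemma}\label{step}
For $1\leq i\leq L$, there are a set $Y_i$ of level $i$ packets, a number $0<w_i\lesssim1$, and a Markov kernel $\pi$ from $Y_i$ to $Y_{i-1}$ such that:
\begin{itemize}
\item[(a)] $\m(Y_{i-1})\leq K^{O(\eta)}w_i\m(Y_i)$, and $\sum_p\m(p)\pi(p,p')\lesssim\m(p')/w_i$.
\item[(b)] If $\pi(p,p')>0$, the interval of $p'$ lies in that of $p$. The cap $\theta$ of $p'$ is the parent of the cap of $p$ if $i>i_*$, and equals it otherwise. Also
$x_{p'}\in x_p+(t_{p'}-t_p)v_\theta+CK^{10C_1}\sigma_{i-1}G_{p'}$.
\item[(c)] Under $\pi(p,\cdot)$, each time interval has probability $O(1/(Kw_i))$.
\item[(d)] $\sum_p|q_p|\pi(p,p')\lesssim|q_{p'}|/(Kw_i^2)$, where the sum is over packets with any one fixed cap.
\end{itemize}
\end{lemma}
\begin{proof}
We construct the sets in increasing order of $i$. Their cardinalities and masses remain polynomially bounded. We may therefore discard quantities below a large negative power of $T$, which we call negligible. Each dyadic pigeonholing then costs $O(\log T)$.

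Suppose that $i\leq i_*$. Let $Z_p$ be the set of members of $Y_{i-1}$ obtained by cutting $p$. Pigeonhole so that $\m(Z_p)\sim w_i\m(p)$ for $p\in Y_i$, and let $\pi(p,\cdot)$ be uniform on $Z_p$. All four properties follow from $\#Z_p\sim w_iK^3$.

Now let $i>i_*$. Fix a cap $\theta$ of level $i-1$ and a dyadic interval of length $\sigma_i$. Rescale so that $\theta=U$, $v_\theta=0$, and the interval is $[0,K)$. Sort the corresponding packets of $Y_{i-1}$ according to spatial squares $Q$ of side $K^{10C_1}$. For each $Q$, retain a subset $Z$ carrying a logarithmic fraction of the mass, in which the masses are comparable and there are $\sim y$ packets at each of $\lambda K$ times.

Let $F:=\psi(t/K)\psi_Q(x)u_\theta$. Here $|\psi|\geq1$ on $[0,1]$ and $\hat\psi$ has small support, while $\psi_Q$ is a bump equal to $1$ on $2Q$ and supported in $3Q$. Up to a negligible error, Proposition \ref{dec} applies to $F$. Since $F$ is band-limited at unit scale up to this error, H\"older's inequality gives
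\[
\m(Z)\lesssim(\lambda Ky)^{1/2}\|F\|_\tau^2,\qquad\tau^2:=(\lambda K/y)^{1/2}.
\]
Expand $\psi_Q$ in a Taylor series inside the convolution $m_S(D)F$. Up to a negligible error, $|m_S(D)F|$ is controlled by the sum of $|\psi(t/K)|\chi_{3Q}|u_{\theta'}|$ over the children $\theta'$ with rectangle $S$.

For $|t|\leq K^2$, the function $u_{\theta'}(t,\cdot)$ is the convolution of $u_{\theta'}(0,\cdot)$ with a kernel that has $L^1$ norm $O((1+|t|/K)^C)$ and is negligible outside $B(0,K^3)$. Larger times are negligible. Consequently,
\[
\m(Z)\lesssim K\sum_{\theta'}\ \inf_{\chi_{4Q}u_{\theta'}(0,\cdot)=a+b}\big((\lambda y)^{1/2}\|a\|_4^2+\lambda\|b\|_2^2\big).
\]
Sort the packets of $\theta'$ whose cells meet $4Q$ into classes $X$ of comparable mass, and let $|X|$ be the total area of their cells. Placing $X$ in the better of $a$ and $b$ costs $O(w(X)\m(X))$, where
\[
w(X):=\min\big(\lambda,(\lambda y/|X|)^{1/2}\big).
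\]
Keep one class for each $\theta'$, and pigeonhole the value of $w(X)$. We obtain a union $X_Q$ of classes and a number $w$, with $w\lesssim w(X)$ for each of them, such that
\[
\m(Z)=K^\eta w\,\m(X_Q).
\]
Finally, pigeonhole over the caps, intervals, and squares so that $w\sim w_i$. Let $Y_i$ be the union of the retained sets $X_Q$, which have bounded overlap. For $p\in Y_i$, choose one $Q$ with $p\in X_Q$, and let $\pi(p,\cdot)$ be uniform on the corresponding $Z$. The last display gives (a), and (b) is immediate. Properties (c) and (d) follow from $w_i\lesssim\lambda$, $|X|\lesssim\lambda y/w_i^2$, and $\#Z\sim\lambda Ky$.
\end{proof}

\emph{A random path.} Choose $p_L\in Y_L$ with probability proportional to mass, and use the kernels to choose $p_{L-1},\dots,p_0$. Given $p_L$, with cap $\theta$, independently choose $\xi$ with density proportional to $|f_\theta|^2$, and put $v:=\nabla\phi(\xi)$. Write $I_i,t_i,x_i,q_i,G_i$ for the data of $p_i$, and set
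\[
\m_i:=\m(Y_L)\prod_{j>i}w_j.
\]
Part (a) gives $\m(Y_0)\leq T^{O(\eta)}\m_0$ and $\PP(p_i=p)\lesssim\m(p)/\m_i$. For $j<i$, put $M:=\sigma_i/\sigma_j$ and $W:=\m_j/\m_i$. Iterating (b)--(d), we obtain
\begin{gather}
G_i\subset CG_j,\qquad q_j\subset x_i+(t_j-t_i)v+A\sigma_iG_i,\label{path}\\
\PP(I_j=J\mid p_i)\lesssim\frac1{MW},\qquad\PP(p_j=p\mid p_i)\lesssim\frac{|q_p|}{MW^2|q_i|}.\label{ker}
\end{gather}
A \emph{test} at level $i$, with ellipse $E$, is an event of the form
\[
\fT_i=\{I_i=I,\ G_i\subset E,\ v\in v_0+E,\ x_i\in x_0+\sigma_iE\}.
\]
Put $\Lambda_i:=T^{C_2\eta}B^2\m_i^{-3}$, where $C_2$ is a large absolute constant. Our aim is to bound the probability of each test by about $\Lambda_i\sigma_i^3\langle E\rangle$.

\emph{The top level.} By \eqref{bes}, the density of $\xi$ is $O(T^{1+\eta}|f|^2/\m_L)$. Hence the density $g$ of $v$ satisfies
\[
\mathbb E\,g(v)^{1/2}=\int g^{3/2}\lesssim(T^{1+\eta}/\m_L)^{3/2}.
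\]
Discard the event $g(v)>\Lambda_LT^3$, which has probability $O(T^{-\eta})$. On its complement, every test at level $L$ has probability $O(\Lambda_L\sigma_L^3|E|)$.

\emph{A single group.} Given the path, choose $y,y'$ independently and uniformly in $G_i$. The \emph{perturbed line} at level $i$ has velocity $v+y$ and position $x_i+\sigma_iy'$ at time $t_i$. Let $\varrho_k$ be the space-time density of its position at a uniformly chosen time in $I_i$, restricted to paths in group $k$. By \eqref{const}, $\m_i\varrho_k$ is controlled by a sum of averages of translates of $|u_\theta|^2$, over the caps of level $\max(i,i_*)$ in that group. Jensen's and Khintchine's inequalities, \eqref{bes}, and the hypothesis on $B$ give
\[
\sum_k\int\varrho_k^{3/2}\leq T^{O(\eta)}B\,\m_i^{-3/2}.
\]
Call a perturbed line \emph{light} if the mean of $\varrho_k^{1/2}$ along it, over $I_i$, is at most $\Lambda_i^{1/2}$. This fails with probability $O(T^{-\eta})$. For each group $k$ and every ellipse $E$,
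\begin{equation}\label{light}
\PP(\text{group }k,\text{ light},\ I_i=I,\ v+y\in v_0+E,\ x_i+\sigma_iy'\in x_0+\sigma_iE)\lesssim\Lambda_i\sigma_i^3|E|.
\end{equation}
To see this, let $a$ be the probability on the left. The lines in question have a density $\varrho'\leq\varrho_k$ supported in a set of volume $O(\sigma_i^3|E|)$. Thus
$a^{3/2}(\sigma_i^3|E|)^{-1/2}\lesssim\int\varrho'\varrho_k^{1/2}\leq a\Lambda_i^{1/2}$.

Discard the paths for which, at some level, the perturbed line is light with conditional probability less than $1/2$. They have probability $O(T^{-\eta})$. On the remaining paths, \eqref{light} gives
\begin{equation}\label{one}
\PP(\fT_i,\text{ group }k)\lesssim\Lambda_i\sigma_i^3|E|.
\end{equation}

\emph{Several groups.} The next lemma is where \eqref{H1} and \eqref{H2} rule out rotation.

\begin{lemma}\label{rot}
Fix $E$ and $v_0$, and consider the paths with $v\in v_0+E+G_i$. At least one of the following holds.
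\begin{itemize}
\item[(a)] These paths belong to $O(1)$ groups.
\item[(b)] There are ellipses $E_l$, for $l\geq0$, with $\langle E_l\rangle\leq2^{l(1+\eta)}\langle E\rangle$ and the following property. For each such path and each $G=aG_i$ with $1\leq a\leq T^{\eta/4}$, there is $l=O(\log T)$, determined by $G$, such that
\[
E+G\subset CE_l,\qquad\sup_z|G\cap(z+E)|\lesssim2^{-l}|G|.
\]
\end{itemize}
Here the semiaxes of $E$ are assumed to be at least $T^{-O(1)}$.
\end{lemma}
\begin{proof}
Fix a group $k$ that occurs, and let $e:=\sup_{y\in E}|n_k\cdot y|$. If $k'$ also occurs, then \eqref{H2} and \eqref{H1'} give
\[
\rho|k-k'|\lesssim\rho+e+T^{-\eta/2}|n_k-n_{k'}|.
\]
The last term can be absorbed by \eqref{H2}. So (a) holds if $e\leq\rho$. If $e>\rho$, then $|n_k-n_{k'}|\lesssim e$, and \eqref{H1'} places every $G$ in the single strip $\{|n_k\cdot y|\leq Ce\}$. Use coordinates in which $E$ is the unit disc. The strip then has bounded width. Let $E_l$ be the disc stretched by $2^l$ along the strip, and choose $2^l\sim\max(1,\operatorname{diam}G)$.
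\end{proof}

\emph{Blocks.} Pigeonhole the conditional probabilities of the realized time intervals, and pass to a subsequence. We obtain a large event $\Omega$ of undiscarded paths and constants $h(i,j)\in[0,i-j]$ such that, on $\Omega$,
\begin{equation}\label{time}
\PP(I_j\mid p_i)=K^{-h(i,j)+o(1)}\qquad(j<i).
\end{equation}
These constants satisfy $h(i,k)\geq h(i,j)+h(j,k)$. Indeed, the Markov property bounds $\PP(\Omega,I_k=J\mid p_i)$ by $K^{-h(i,j)-h(j,k)+o(1)}$. At most $K^{h(i,k)+o(1)}$ intervals $J$ occur for each $p_i$, and $\Omega$ is large.

Partition $[0,L]$ into blocks $[j,i]$ of length $n^k$, and let $g_k$ equal $1-h(i,j)/n^k$ on each block. As $k$ decreases, these functions form a submartingale with values in $[0,1]$. Hence $\sum\|g_k-g_{k-1}\|_2^2\leq1$, with respect to normalized measure. Choose $N_0<k\leq N_0+N_1$ with $\|g_k-g_{k-1}\|_2\leq N_1^{-1/2}$, and use the blocks of length $b:=n^k$. Then $M=K^b$ satisfies
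\[
A\leq M^\eta,\qquad M\leq T^{\eta/20}.
\]
Call a block \emph{regular} if the mean of $|g_k-g_{k-1}|$ on it is at most $\varsigma/10$. The proportion of irregular blocks is at most $\eta$. The \emph{slope} of a block is $s:=h(i,j)/b$. On a regular block, superadditivity gives
\begin{equation}\label{lin}
|h(i,l)-s(i-l)|\leq\varsigma b/10
\end{equation}
for each multiple $l$ of $b/n$ in $[j,i]$. For the upper bound, use $h(i,l)\leq h(i,j)-h(l,j)$.

We now descend through the blocks. At each endpoint $i$, we construct a large event $\Omega_i\subset\Omega$ and a number $\beta_i\geq1$ such that all tests satisfy
\begin{equation}\label{cap}
\PP(\Omega_i\cap\fT_i)\lesssim\beta_i\Lambda_i\sigma_i^3\langle E\rangle.
\end{equation}
We have shown this for $\Omega_L=\Omega$ and $\beta_L=1$. Assume it at level $i$, and let $[j,i]$ be the next block. Note that $\Lambda_j=W^{-3}\Lambda_i$. Also, \eqref{ker} and \eqref{time} give
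\begin{equation}\label{W}
W\leq M^{s-1+o(1)}.
\end{equation}

\subsection{Irregular or sparse case}
Suppose that the block is irregular or that $s<\eta$, and take $\Omega_j:=\Omega_i$. By \eqref{path}, a test at level $j$ with ellipse $E$ is contained in a test at level $i$ with ellipse $CAE$. So \eqref{cap} holds at level $j$ provided that $\beta_j\geq A^2(MW)^3\beta_i$. By \eqref{W}, we may take $\beta_j=M^{6\eta}\beta_i$ if $s<\eta$, and $\beta_j=M^4\beta_i$ in any case.

\subsection{Regular case}
Suppose that the block is regular and that $s\geq\eta$. Consider the joint law of the path and its perturbed line at level $i$, restricted to $\Omega_i$ and to light lines. This measure has large mass.

We first check that, under this measure and for ellipses with semiaxes at least $M^{-L-2}$,
\begin{equation}\label{input}
\PP(I_i=I,\ v+y\in v_0+E,\ x_i+\sigma_iy'\in x_0+\sigma_iE)\lesssim\beta_i\Lambda_i\sigma_i^3\langle E\rangle.
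\end{equation}
In case (a) of Lemma \ref{rot}, this follows from \eqref{light}. In case (b), sort the paths by the index $l$ of $G_i$. Those that can contribute lie in a test with ellipse $CE_l$. Each of $y$ and $y'$ takes a suitable value with conditional probability $O(2^{-l})$. Thus \eqref{cap} and the convergence of $\sum2^{-2l}2^{l(1+\eta)}$ give \eqref{input}.

Take $\ell:=(p_i,v,y,y')$ as the label and $(t_j-t_i)/\sigma_i$ as the time. Discard the labels for which the conditional probability of the retained event is less than half its total probability. In the unrestricted law, the later intervals depend on $\ell$ only through $p_i$. So by \eqref{time}, each remaining label charges at most $K^{h(i,l)+o(1)}$ intervals of level $l$, each with conditional probability at most $K^{-h(i,l)+o(1)}$. By \eqref{lin} and the choice of $n$, hypothesis (i) of Theorem \ref{OA} holds.

Condition on $I_i$ and on the spatial square of side $\sigma_i$ containing $x_i+\sigma_iy'$. Rescale, apply Theorem \ref{OA} with $D=L+2$ and $\iota\to0$ slowly, and add the resulting measures. A test with a bounded ellipse receives contributions from $O(1)$ squares. We obtain a measure $\nu$ of large mass, dominated by the retained law of $(\ell,I_j)$, such that
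\begin{multline}\label{output}
\nu\big(I_j=J,\ v+y\in v_0+E,\ x_i+\sigma_iy'+(t_j-t_i)(v+y)\in x_0+\sigma_jE\big)\\
\lesssim M^{-1-2s+12\eta}\beta_i\Lambda_i\sigma_i^3\langle E\rangle.
\end{multline}
This covers every $E$ that contains a packet shape. Such an ellipse has semiaxes $\gtrsim1/T$. If a semiaxis exceeds $1$, we truncate it to $1$, use the boundedness of the velocities, and cover the position condition by translates.

Let $\mathcal G$ be the set of triples $(p_i,v,I_j)$ at which the marginal of $\nu$ has density at least $\|\nu\|/2$ with respect to their unrestricted law. Define
\[
\Omega_j:=\Omega\cap\{(p_i,v,I_j)\in\mathcal G\}.
\]
This event has probability at least $\|\nu\|/2$, so it is large.

Fix a test $\fT_j$. In case (a) of Lemma \ref{rot}, the desired bound follows from \eqref{one}. In case (b), sort the paths in $\Omega_j\cap\fT_j$ by the index $l$ of $MAG_i$. By \eqref{path}, every perturbed line of such a path satisfies the event in \eqref{output} with $CE_l$ in place of $E$. By the definition of $\mathcal G$, the triples that arise have unrestricted probability at most
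\[
M^{-1-2s+O(\eta)}\beta_i\Lambda_i\sigma_i^3\,2^l\langle E\rangle.
\]
Here we used $2^l\lesssim MA$, which holds because $G_i\subset CE$.

Given such a triple, the cell $q_j$ must lie in a translate of $2\sigma_jE$ and in a translate of $A\sigma_iG_i$. By Lemma \ref{rot}, their intersection has area $O(2^{-l}A^2|q_i|)$. The cap of $p_j$ is determined by $p_i$, so the possible cells are disjoint. By \eqref{ker} and \eqref{time}, the conditional probability of $\fT_j$ is therefore at most
\[
M^{s-1+o(1)}W^{-2}A^22^{-l}.
\]
Multiply these two bounds and sum over $l$. Using \eqref{W}, we obtain
\[
\PP(\Omega_j\cap\fT_j)\leq M^{O(\eta)}M^{1-s}W^{-2}\beta_i\Lambda_i\sigma_j^3\langle E\rangle\leq M^{O(\eta)}\beta_i\Lambda_j\sigma_j^3\langle E\rangle.
\]
Thus \eqref{cap} holds with $\beta_j=M^{O(\eta)}\beta_i$.

\subsection{Conclusion}
Since the proportion of irregular blocks is at most $\eta$, we have $\beta_0\leq T^{O(\eta)}$. Every path ends at a packet meeting $Y$. Hence $\Omega_0$ is covered by $O(\#Y)$ tests at level $0$ whose ellipses are discs of bounded radius. Therefore
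\[
T^{-o(1)}\leq\PP(\Omega_0)\leq T^{O(\eta)}B^2\m_0^{-3}\,\#Y.
\]
As $\m(Y_0)\leq T^{O(\eta)}\m_0$, this is \eqref{target}, and Theorem \ref{sq} is proved. \qed

\begin{thebibliography}{99}
\bibitem{Be} I. Bejenaru, \emph{The multilinear restriction estimate: a short proof and a refinement}, Math. Res. Lett. 24 (2017).
\bibitem{BCT} J. Bennett, A. Carbery, and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. 196 (2006).
\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).
\bibitem{Br} B. Bruce, \emph{Local extension estimates for the hyperbolic hyperboloid in three dimensions}, arXiv preprint, 2020.
\bibitem{BMV} S. Buschenhenke, D. M\"uller, and A. Vargas, \emph{Fourier restriction for smooth hyperbolic 2-surfaces}, Math. Ann. 387 (2023).
\bibitem{CKZ} A. Carbery, C. Kenig, and S. Ziesler, \emph{Restriction for homogeneous polynomial surfaces in $\R^3$}, Trans. Amer. Math. Soc. 365 (2013).
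\bibitem{CL} C.-H. Cho and J. Lee, \emph{Improved restriction estimate for hyperbolic surfaces in $\R^3$}, J. Funct. Anal. 273 (2017).
\bibitem{Co} A. C\'ordoba, \emph{Geometric Fourier analysis}, Ann. Inst. Fourier 32 (1982).
\bibitem{CS} S. Craig and B. Stovall, \emph{End-line Fourier restriction for hyperbolic surfaces in three dimensions}, arXiv:2611.17553.
\bibitem{DW} C. Demeter and S. Wu, \emph{Restriction and decoupling estimates for the hyperbolic paraboloid in $\R^3$}, arXiv:2505.09037.
\bibitem{GLX} S. Guo, D. Liu, and Y. Xi, \emph{Restriction estimates for surfaces with negative curvature in $\R^3$}, arXiv:2606.16766.
\bibitem{GO} S. Guo and C. Oh, \emph{A restriction estimate for surfaces with negative Gaussian curvatures}, Peking Math. J. 7 (2024).
\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou, and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).
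\bibitem{GMO} L. Guth, D. Maldague, and C. Oh, \emph{$l^2$ decoupling theorem for surfaces in $\R^3$}, arXiv preprint, 2024.
\bibitem{IM} I. Ikromov and D. M\"uller, \emph{Fourier restriction for hypersurfaces in three dimensions and Newton polyhedra}, Princeton Univ. Press, 2016.
\bibitem{KP} K. Kurdyka and A. Parusi\'nski, \emph{Quasi-convex decomposition in o-minimal structures. Application to the gradient conjecture}, Adv. Stud. Pure Math. 43 (2006).
\bibitem{LV} S. Lee and A. Vargas, \emph{On the cone multiplier in $\R^3$}, J. Funct. Anal. 263 (2012).
\bibitem{Li} J. Li, \emph{$L^2$ affine Fourier restriction theorems for smooth surfaces in $\R^3$}, Indiana Univ. Math. J.
\bibitem{LY} J. Li and T. Yang, \emph{Decoupling for smooth surfaces in $\R^3$}, arXiv preprint, 2021.
\bibitem{Ob} D. Oberlin, \emph{A uniform Fourier restriction theorem for surfaces in $\R^3$}, Proc. Amer. Math. Soc. 132 (2004).
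\bibitem{OA1} OpenAI, \emph{Elliptic capacity propagation and Fourier restriction to the sphere}, preprint, September 2026, github.com/openai/math.
\bibitem{OA2} OpenAI, \emph{Diagonal Fourier extension for positively curved surfaces in three dimensions}, preprint, September 2026.
\bibitem{OA3} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, preprint, October 2026.
\bibitem{Sj} P. Sj\"olin, \emph{Fourier multipliers and estimates of the Fourier transform of measures carried by smooth curves in $\R^2$}, Studia Math. 51 (1974).
\bibitem{Tao} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. 96 (1999).
\bibitem{WW} H. Wang and S. Wu, \emph{Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv preprint, 2024.
\end{thebibliography}
\end{document}
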